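# Ultrametricity in diluted 3d Edwards–Anderson spin glasses and in long-range spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equilibrium states of the three-dimensional nearest-neighbour Edwards–Anderson model with site dilution are ultrametric. The result holds at every positive temperature and for every spin concentration up to 1/2, a range that extends above the percolation threshold. No perturbation is added to the Hamiltonian, and stochastic stability is derived rather than assumed. The same holds on the undiluted lattice, in any dimension, if every pair of spins has a coupling of nonzero variance, however small. The method is to show that a finite change of the pair couplings can imitate any even multi-spin interaction. Together with recent estimates for the one-dimensional power-law spin glass, our theorem shows that the global overlaps of that model form a nontrivial ultrametric tree at low temperature.

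---

How much of the mean-field theory of spin glasses [1] survives in finite dimension has been debated since the droplet picture [2] was proposed. The most specific prediction of the theory is ultrametricity (UM): among the three mutual overlaps of three equilibrium configurations, the two smallest coincide.

Franz and Ricci-Tersenghi [3] tested this prediction in the 3$d$ Edwards–Anderson (EA) model by simulating the aging of two replicas held at a fixed overlap. Their data point to a dynamical form of UM, from which static UM follows under the hypothesis of stochastic stability [4]. Later simulations, in and out of equilibrium, have been read in opposite ways [5].

On the rigorous side, Panchenko [6] showed that UM follows from the Ghirlanda–Guerra (GG) identities [7], provided they hold for all functions of the overlap. In the EA model, integration by parts gives them only for linear functions of the link overlap [8]. The full family was obtained by Contucci, Mingione and Starr [9] after adding generic perturbations to the Hamiltonian. Infinite-volume arguments, which also use multi-spin couplings, give single-replica equivalence [10]. They give UM if the pure states are countable and the overlap takes finitely many values [11].

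Perturbations have recently been removed in mean-field models [12], and in the EA model in the limit $d\to\infty$ [13]. In fixed dimension, Franz, Parisi and Ricci-Tersenghi [14] proved replica symmetry breaking in the one-dimensional power-law model and left UM open.

In this paper we prove static UM and the full GG identities in fixed dimension, for two families of unperturbed pair Hamiltonians, with no assumption on the pure states. To our knowledge this is the first result of the kind. The undiluted, strictly nearest-neighbour model simulated in [3] is not covered, and we make no claim about dynamics.

The Hamiltonian is $H(\sigma)=-\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y$, with Ising spins on $\mathbb Z^d$. The $J_{xy}$ below are independent standard normal variables.

* **Model I (site-diluted EA).** Here $d\ge3$ and $K_{xy}=\eta_x\eta_yJ_{xy}$ on nearest-neighbour bonds. The occupation numbers $\eta_x\in\{0,1\}$ are independent, with mean $0<p\le 1/2$. For convenience, vacant sites carry free spins. The site percolation threshold satisfies $p_c<1/2$ [15], and numerically $p_c\simeq0.31$ in $d=3$.
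* **Model II (pair couplings with a tail).** Here $d\geq 1$ and $K_{xy}=a(x-y)J_{xy}$ for all pairs, with $a(x)=a(-x)>0$ and $\sum_x a(x)^2<\infty$. We put $\eta\equiv p=1$. This includes power laws, and also the 3$d$ EA model with further-neighbour couplings that are arbitrarily weak and decay arbitrarily fast.

Write $\omega=(\eta,J)$, and let $\Gamma_L$ be the Gibbs measure on the torus of side $L$. (In model II, $a$ is evaluated at a shortest representative of $x-y$, chosen by a translation-invariant rule.) A *periodic limit* is a subsequential weak limit $(\omega,\Gamma)$ of the periodic extensions of $(\omega,\Gamma_L)$. This is the metastate construction of [16]. Replicas $\sigma^1,\sigma^2,\dots$ are drawn independently from $\Gamma$, and $\mathbb P,\mathbb E$ refer to the joint law of everything. This law is invariant under translations, permutations of the replicas, and reversal of any one replica.

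A function is *local* if it depends on finitely many variables. It is *even* or *odd* in a replica according to its parity under reversal. A bounded local function has a spatial average, defined as the upper limit of its averages over the translations in $[-r,r]^d$. By the ergodic theorem this is almost surely a limit.

Let $\mathcal I_n$ be the $\sigma$-field generated by the spatial averages of bounded local functions of $(\omega,\sigma^1,\dots,\sigma^n)$. An $\mathcal I_n$-measurable function is unaffected by translations, and by changes of finitely many spins or disorder variables. Let $\mathcal T$ consist of the even events of $\mathcal I_1$. It records one-replica densities such as the energy, so conditioning on it selects a thermodynamic phase.

Let $f(\omega,\sigma)$ be a bounded local vector-valued function, even or odd. Its *overlap* $R_{ll'}=R^f_{ll'}$ is the spatial average of $f(\omega,\sigma^l)\cdot f(\omega,\sigma^{l'})$. The site overlap $q$ corresponds to $f=\eta_0\sigma_0/\sqrt p$. The link overlap $Q$ corresponds to $f=(\eta_0\eta_{e_i}\sigma_0\sigma_{e_i})_{i\le d}/(p\sqrt d)$. Thus overlaps are measured in a window that tends to infinity after the volume does.

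**Theorem.** *Consider any periodic limit of model I or II, at any inverse temperature $0<\beta<\infty$.*

*(i) If $f$ is even, then almost surely*
$$R_{12}\ge\min\{R_{13},R_{23}\}. \tag{1}$$
*If $f$ is odd, then (1) holds for $|R|$, and $R_{12}R_{13}R_{23}\ge0$. In particular $Q$ and $|q|$ are ultrametric.*

*(ii) Every $\mathcal T$-measurable function takes almost surely the same value in all replicas. If $g_{12}$ is bounded, $\mathcal I_2$-measurable and even in both replicas, then for $n\geq 2$*
$$\mathbb E[g_{1,n+1}\mid\mathcal I_n]=\frac1n\,\mathbb E[g_{12}\mid\mathcal T]+\frac1n\sum_{l=2}^n g_{1l}. \tag{2}$$
*In model II, $\mathcal T$ is trivial.*

*(iii) In model I, given $\mathcal T$, the quantity $|q_{12}|$ and every even overlap $R_{12}$ are nondecreasing functions of $Q_{12}$.*

An ultrametric array satisfying the GG identities is determined by the law of one entry, and it is the corresponding Ruelle cascade [17]. Hence, given $\mathcal T$, the array $|q_{ll'}|$ has exactly the mean-field form. Part (iii) is a form of overlap equivalence [18]. Setting $q_0=|q_{23}|$, $C=|q_{12}|$ and $D=|q_{13}|$, part (i) gives $D=\min\{C,q_0\}$ whenever $C\ne q_0$. This is the equilibrium counterpart of the relation tested in [3].

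The idea of the proof is as follows. Every finite pattern of couplings occurs somewhere in an infinite sample, to any accuracy, so imposing one more such pattern cannot change the statistics of the overlaps. Suitable patterns act as multi-spin interactions and disturb nothing else. The sample is therefore already stable under the perturbations that are usually added by hand. The main difficulty is to find room for these patterns when only neighbouring spins interact.

We first make the insensitivity to finite patterns precise. Call $\omega'$ a *modification* of $\omega$ if the two differ in finitely many variables. Let $\Gamma_{\omega'}\propto e^{-\beta(H_{\omega'}-H_\omega)}\Gamma$, and let $\langle\cdot\rangle_{\omega'}$ be the average over independent replicas from it.

For a finite set $F$ of disorder variables, let $\Gamma^F$ be $\Gamma$ reweighted so as to remove the terms of $H$ that involve $F$. Then
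$$\omega_F\ \text{ is independent of }\ (\omega_{F^c},\Gamma^F). \tag{3}$$
This is immediate on the torus, and it passes to the limit because the reweighting is continuous. In model I, $\Gamma$ is also a Gibbs state for $\omega$, by the same continuity.

**Lemma 1.** *Let $\Phi$ be bounded and $\mathcal I_n$-measurable. Let $\psi$ be a function of finitely many occupation numbers and spins of the first $n$ replicas. Suppose $\mathbb E[\Phi\psi\mid\omega]=0$ almost surely. Then, for almost every $\omega$ and all its modifications $\omega'$,*
$$\mathbb E\big[\langle\Phi\psi\rangle_{\omega'}\mid\omega\big]=0,$$
*where $\psi$ is evaluated with the occupation numbers of $\omega'$.*

*Proof.* Fix $F$ and consider modifications inside $F$. Since $\Phi$ does not depend on $\omega_F$, (3) shows that the left side is a function $G(\omega'_F,\omega_{F^c})$. It is continuous in $\omega'_F$ by dominated convergence. By hypothesis $G(\omega_F,\omega_{F^c})=0$ almost surely. The law of $\omega_F$ has full support, so by Fubini's theorem $G(\cdot,\omega_{F^c})\equiv0$ for almost every $\omega_{F^c}$. There are countably many $F$. ∎

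The second ingredient is the known fact that pair interactions with hidden spins are universal [19]. We include a short construction.

**Lemma 2.** *Let $w>0$ be an even function on $\{\pm1\}^V$, with $V$ finite and nonempty. Up to a constant factor, $w$ is approximated arbitrarily well by the Boltzmann weight of a zero-field pair Hamiltonian on $V$ and $2^{|V|-1}$ hidden spins, summed over the hidden spins.*

*Proof.* Rescale so that $w>1$, and fix $o\in V$. For each configuration $s$ with $s_o=1$, define $c_s$ by $1+e^{2c_s}=w(s)$, and put
$$u_s(\sigma)=c_s+\lambda\sum_{i\ne o}(s_i\sigma_o\sigma_i-1).$$
Introduce a hidden spin $\xi_s$. The expression $(1+\xi_s\sigma_o)u_s$ is a constant plus pair terms, and
$$\sum_{\xi_s=\pm1}e^{(1+\xi_s\sigma_o)u_s}=1+e^{2u_s}.$$
As $\lambda\to\infty$ this tends to $w(s)$ if $\sigma=\pm s$, and to $1$ otherwise. Take the product over $s$. ∎

In model I we shall move a finite piece of the sample into a large distant cavity and rebuild it there. The piece stays connected to the rest of the sample by wires that run through vacancies. The next lemma says that there is always room for enough wires. It is the only place where $p\le1/2$ and $d\ge3$ are used.

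**Lemma 3.** *In model I, almost surely, for every finite $A\subset\mathbb Z^d$ there are disjoint finite sets $U\supset A$ and $S$ with the following properties.*

*(a) Every occupied neighbour of an occupied site of $U$ lies in $U\cup S$.*

*(b) For all large $N$ there are disjoint finite connected sets $Y_1,\dots,Y_N$, made of vacant sites and sites of $U\cup S$. Each site of $S$ belongs to one of them, no two sites of $S$ belong to the same one, and any two of the sets are joined by a bond with no end in $S$.*

*Proof.* We may take $A$ to be a box. Using extra randomness, colour the sites black or white, independently and with equal probabilities, so that every occupied site is black. White sites are then vacant. A *ray* is an infinite self-avoiding path of one colour. Since $p_c<1/2$, two standard facts hold almost surely.

* (P1) For a suitable fixed $h$, every slab $j<x_1\le j+h$ contains a white ray [20].
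* (P2) Outside any finite set there is exactly one infinite white cluster. This follows from uniqueness of the infinite cluster [21], since any finite set is black with positive probability.

For a box $B\supset A$, obtain the graph $G_B$ from the lattice by deleting each bond whose ends both lie outside $B$ and have different colours. A finite set $S$ is a *cut* if no component of $G_B\setminus S$ contains rays of both colours. The inner boundary $\partial B$ is a cut, so a cut of minimum size has at most $|\partial B|$ sites.

*Step 1: choice of the box.* Let $E(B,A)$ be the event that some minimum cut $S$ avoids $A$, and the component of $A$ in $G_B\setminus S$ contains no black ray. This event does not depend on the colours inside $B$. Whenever some minimum cut avoids $A$, either $E(B,A)$ or its colour-reversed version occurs, and the two have equal probability.

Let $B_n=[-n,n]^d$. A minimum cut for $B_n$ meets at most $|A||\partial B_n|=O(n^{d-1})$ translates of $A$. Averaging over translates, we find for each large $n$ a point $x_n\in B_{n/2}$ with $\mathbb P(E(B_n,A+x_n))\ge1/3$.

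By translation invariance, infinitely many of the events $E(B_n-x_n,A)$ occur with probability at least $1/3$. The boxes $B_n-x_n$ contain $B_{n/2}$, so this is a tail event and has probability one. From now on fix $B$ and $S$ realizing $E(B,A)$, and let $m=|S|$.

*Step 2: the set $U$.* By (P2), the white rays of $G_B\setminus S$ all lie in one component $W$. Let $W_A$ be the component of $A$. Neither contains a black ray. Let $U$ consist of the sites of $W\cup W_A$ that are black or lie in $B$.

A site of $U\setminus B$ belongs to a black cluster of $\mathbb Z^d\setminus(B\cup S)$, and this cluster is finite because it contains no ray. The cluster is adjacent to $B$: otherwise it would be an entire component of $G_B\setminus S$, different from $W$ and $W_A$. There are finitely many such clusters, so $U$ is finite. Property (a) holds because $G_B$ contains all bonds between black sites.

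*Step 3: the cavity.* Let $N\ge(m+1)h$. Setting all coordinates beyond the third to zero, define for $1\leq i\leq N$
$$X_i=\{(i,t,0):1\le t\le N\}\cup\{(t,i,-1):1\le t\le N\},\qquad X=\bigcup_iX_i .$$
The $X_i$ are disjoint and connected. The bond from $(i,j,0)$ to $(i,j,-1)$ joins $X_i$ to $X_j$. Call the sites $(jh,1,0)$, $1\le j\le m+1$, the *ports*. They lie in different $X_i$.

Consider the event that the cube $\Lambda=B_{N+m}$ is white, and that $m+1$ disjoint white rays start at the ports and otherwise avoid $X$. It has positive probability. Indeed, by (P1) each slab $(j-1)h<x_1\le jh$ contains a white ray avoiding $X$. Whitening finitely many sites joins this ray to the $j$th port, within the slab and without meeting the rest of $X$.

By ergodicity, translates of this event occur arbitrarily far away, almost surely for all $m$ and $N$. Choose one whose cube misses $B\cup S$, and keep the names $\Lambda$, $X$, $X_i$ for the translated sets. One of the $m+1$ rays misses $S$, so $\Lambda\subset W$.

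*Step 4: the wires.* Consider the subgraph of $G_B$ induced by $S$, $W\setminus X$ and the ports. We claim that it contains $m$ disjoint paths from $S$ to the ports. If not, Menger's theorem gives a set $S'$ with $|S'|<m$ that meets every such path. We show that $S'$ is then a cut, which contradicts the minimality of $S$.

The cube $\Lambda$ contains $m$ disjoint connected shells around $X$, at sup-distances $N+1,\dots,N+m$ from its centre. Some shell $Z$ and some port ray $\gamma$ miss $S'$, and $\gamma$ crosses $Z$. Suppose a component of $G_B\setminus S'$ contains rays of both colours. By (P2) it contains $\gamma$, and hence $Z$.

Start at a site of the black ray beyond its last visit to $S$. This site is not in $W$, so it is outside $\Lambda$. Walk in $G_B\setminus S'$ until first reaching $Z$, then along $Z$ to $\gamma$, then back along $\gamma$ to its port. This walk avoids $S'$ and meets $X$ only at the port. It starts outside $W$ and ends in $W$, so it visits $S$, and after its last visit it stays in $W$. Its final part contains a path from $S$ to a port that lies in the subgraph and avoids $S'$, which is impossible. So $S'$ is a cut, and the claim follows.

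Each of the $m$ paths contains exactly one site of $S$. Stop each path at its first port and attach it to the corresponding $X_i$, leaving the other $X_i$ unchanged. Every site of $W$ is white or in $U$, so the resulting sets $Y_i$ satisfy (b). ∎

We can now imitate an arbitrary even interaction. Let $A$ be a finite set of sites and $V_0$ a finite, possibly empty, set of auxiliary spins. Let $b>0$ be an even function of the spins in $A\cup V_0$. Denote by $\Gamma_b$ the probability measure proportional to $b\cdot(\Gamma\otimes\text{uniform measure on }V_0)$, and by $\langle\cdot\rangle_b$ the corresponding replica average.

**Proposition.** *For almost every $\omega$, all $A,V_0,b$ and all $\varepsilon>0$, there are a modification $\omega'$, a finite set $\Delta$ and a map $\iota:A\cup V_0\to\mathbb Z^d$ such that the laws of*
$$\big((\sigma_{\iota(v)})_{v\in A\cup V_0},\sigma_{\Delta^c}\big)\ \text{under }\Gamma_{\omega'}\qquad\text{and}\qquad\big((\sigma_v)_{v\in A\cup V_0},\sigma_{\Delta^c}\big)\ \text{under }\Gamma_b$$
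*are within $\varepsilon$ in total variation, on average over $\Gamma$ given $\omega$. In model I, any two prescribed elements of $V_0$ can be sent to neighbouring sites that are occupied in $\omega'$.*

*Proof for model I.* Take $U$ and $S$ from Lemma 3, and put $V=U\cup S\cup V_0$. By (a),
$$w=b\,\exp\Big(\beta\sum_{\{x,y\}\cap U\ne\emptyset}K_{xy}\sigma_x\sigma_y\Big)$$
is a positive even function of the spins in $V$. Approximate it by the pair model of Lemma 2. Take $N$ large, and assign a different set $Y_i$ to each spin of that model, giving each site of $S$ the set that contains it.

Let $\Delta=(U\cup\bigcup_iY_i)\setminus S$. The sites of $\Delta\setminus U$ are vacant, so every nonzero coupling that meets $\Delta$ also meets $U$. By the Gibbs property, removing these couplings from $\Gamma$ leaves free spins on $\Delta$ and a measure $\mu$ on the spins outside. Under $\Gamma_b$, the law of $(\sigma_U,\sigma_{V_0},\sigma_{\Delta^c})$ is therefore proportional to $w\,\mu$.

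To define $\omega'$, occupy all sites of $\Delta\cup S$. Choose the $J'$ so that $K'=K$ on bonds that do not meet $\Delta$. On the remaining bonds set $K'$ as follows.

* Put a large positive value $\kappa$ on every bond inside a set $Y_i$.
* Put each coupling of the pair model, divided by $\beta$, on one bond that joins the two corresponding sets and has no end in $S$.
* Put zero elsewhere.

As $\kappa\to\infty$, each $Y_i$ acts as a single spin, as in the minor embeddings of [22]. Let $\iota(v)$ be any site of the set assigned to $v$. Summing over the remaining spins of $\Delta$ gives a law proportional to $w'\mu$, where $w'/w$ is uniformly as close to $1$ as we wish. For the last assertion, let $\iota$ select the ends of a bond joining the two sets. ∎

*Proof for model II.* For a finite set $Y$, let $\delta_Y(\Gamma)$ be the total variation distance between $\Gamma$ and the measure obtained by resampling the spins in $Y$ as independent fair signs. We first show that, for every $\varepsilon'>0$, $\mathbb E[\delta_Y\mid\omega]<\varepsilon'$ with positive probability.

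On the torus write $\Gamma_L\propto e^{-\beta H_Y}\Gamma_L^Y$, where $H_Y$ collects the terms that meet $Y$. The measure $\Gamma^Y_L$ does not depend on these terms and has free spins on $Y$. Hence
$$\delta_Y(\Gamma_L)\le2\,\Gamma^Y_L\big(|e^{-\beta H_Y}-1|\big).$$
Given $s>0$, choose $r$ so that the terms of $\beta H_Y$ of length greater than $r$ have total variance at most $s^2$, uniformly in $L$. Let $\mathcal C$ be the event that $\beta\sum|K_{xy}|<s$, where the sum runs over the other terms of $H_Y$. Its probability is positive and independent of $L$ for large $L$. With $z$ a standard normal variable,
$$\mathbb E[\delta_Y(\Gamma_L)\mid\mathcal C]\le2\,\mathbb E\big(e^{s+s|z|}-1\big).$$
The bound passes to the periodic limit, because $\mathcal C$ is open and $\delta_Y$ is lower semicontinuous. It tends to zero with $s$, which proves the assertion. By ergodicity of $\omega$, almost surely infinitely many translates of each $Y$ satisfy $\mathbb E[\delta_Y\mid\omega]<\varepsilon'$, for every $\varepsilon'>0$.

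Now fix a pair model approximating $b$, by Lemma 2. Place $V_0$ and the hidden spins on such a translate $\Delta$, disjoint from $A$, and let $\iota$ be the identity on $A$. Add the couplings of the pair model to $\beta K$. This is a modification, because $a>0$. It multiplies $\Gamma$ by a positive weight whose upper and lower bounds were fixed before $\varepsilon'$ was chosen. Replacing $\Gamma$ by its resampled version therefore costs $O(\varepsilon')$ on average. After this replacement, summing over the hidden spins gives the required approximation of $\Gamma_b$. ∎

Stochastic stability now follows. Let $0\le k\le n$ with $n\geq1$, and let $\Phi$ be bounded and $\mathcal I_n$-measurable with $\mathbb E[\Phi\mid\mathcal I_k]=0$. Let $\psi$ be a bounded local function of $\omega$ and the first $k$ replicas. By translation invariance, $\psi$ can be replaced in $\mathbb E[\Phi\psi]$ by its spatial average, which is $\mathcal I_k$-measurable. Thus $\mathbb E[\Phi\psi]=0$. Since $\psi$ may be multiplied by any bounded local function of $\omega$, we get $\mathbb E[\Phi\psi\mid\omega]=0$.

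Lemma 1 therefore applies to every local function of the spins of the first $k$ replicas. Take such a $\psi$, enlarge $A$ to contain its support, and use the Proposition with $V_0=\emptyset$. The function $\Phi$ does not depend on the spins in $\Delta$. Applying Lemma 1 to $\psi$ with its arguments relabelled by $\iota$, and letting $\varepsilon\to0$, we obtain
$$\mathbb E\big[\langle\Phi\psi\rangle_b\mid\omega\big]=0\qquad\text{for every positive even local }b. \tag{4}$$
For $k=0$ this says that no even local interaction changes the joint law of the overlaps. For $k=1$ it is a lattice version of the Franz–De Sanctis identities [23], which in mean-field models are enforced by a perturbation.

As in that setting, we differentiate in $b$. Put $b=e^{t\sigma_I}$, where $\sigma_I=\prod_{x\in I}\sigma_x$ and $|I|$ is even. The derivative of (4) at $t=0$ gives
$$\mathbb E\Big[\Phi\psi\Big(\sum_{l=1}^n\sigma_I^l-n\sigma_I^{n+1}\Big)\,\Big|\,\omega\Big]=0 .$$
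The terms with $l\le k$ vanish separately, since they involve only the first $k$ replicas.

Let $g_l=g(\omega,\sigma^1,\dots,\sigma^k;\sigma^l)$ be any bounded measurable function that is even in its last argument. It is an $L^1$ limit of finite sums of terms $\chi(\omega)\psi\,\sigma_I^l$ with $\chi$ bounded and $|I|$ even: approximate it by local functions, and symmetrize under reversal of $\sigma^l$. Hence $ng_{n+1}-\sum_{l=k+1}^ng_l$ is orthogonal to every $\Phi$ as above.

The conditional expectation of this variable given $\mathcal I_n$ therefore equals its conditional expectation given $\mathcal I_k$. Evaluating the latter by replica symmetry, we find
$$n\,\mathbb E[g_{n+1}\mid\mathcal I_n]=\sum_{l=k+1}^n\mathbb E[g_l\mid\mathcal I_n]+k\,\mathbb E[g_{k+1}\mid\mathcal I_k]. \tag{5}$$
This is the identity from which we deduce the Theorem.

*Proof of (i).* We follow Panchenko's scheme of duplicating replicas and comparing barycentres [6]. With (5) available for every $k$, the duplication is short and also controls the signs.

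Write $r^*=r$ if $f$ is even and $r^*=|r|$ if $f$ is odd. Let $\mathcal S_n$ be the support of the law of $(R_{ll'})_{l,l'\le n}$. It is a compact set of Gram matrices, with entries bounded by $M=\sup|f|^2$.

Let $k\geq1$, $r\in\mathcal S_{k+1}$ and $c\ge\max_{j\le k}r^*_{j,k+1}$. We claim that for every $m$ there is $r'\in\mathcal S_{k+m}$ with
$$r'_{jj'}=r_{jj'},\qquad r'_{jl}=r_{j,k+1},\qquad (r'_{ll'})^*\le c \tag{6}$$
for all $j,j'\le k$ and all distinct $l,l'>k$.

Fix $\varepsilon>0$. Let $G_l$ be the event that $(R_{jl})_{j\le k}$ is within $\varepsilon$ of $(r_{j,k+1})_{j\le k}$ in every entry, up to a common sign if $f$ is odd. This event is even in $\sigma^l$. Put $\nu=\mathbb P(G_{k+1}\mid\mathcal I_k)$. For $n\ge k$, let $E_n\in\mathcal I_n$ be the event that

* $(R_{jj'})_{j,j'\le k}$ is within $\varepsilon$ of $(r_{jj'})_{j,j'\le k}$, and $\nu>0$;
* $G_l$ occurs for $k<l\le n$;
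* $R^*_{ll'}\le c+\varepsilon$ for $k<l<l'\le n$.

Since $r\in\mathcal S_{k+1}$, we have $\mathbb P(E_k)>0$. On $E_n$, identity (5) gives
$$\mathbb P(G_{n+1}\mid\mathcal I_n)=\frac{n-k+k\nu}{n}.$$
Also on $E_n$, each replica $l$ with $k<l\leq n$ satisfies $R^*_{lj}\le c+\varepsilon$ for all other $j\le n$. Identity (5), used with $l$ as the only distinguished replica, then gives
$$\mathbb P(R^*_{l,n+1}>c+\varepsilon\mid\mathcal I_n)\le\frac1n .$$
Subtracting these $n-k$ bounds, we get $\mathbb P(E_{n+1}\mid\mathcal I_n)\ge k\nu/n>0$ on $E_n$. By induction $\mathbb P(E_{k+m})>0$. If $f$ is odd, reverse replicas to fix the signs. Letting $\varepsilon\to0$ proves (6) by compactness.

Now take $r\in\mathcal S_3$, labelled so that $c=r^*_{23}$ is the largest of the three starred off-diagonal entries. If $f$ is odd, reverse replica 3 if necessary so that $r_{23}=c$. Use (6) to make $m$ copies of replica 3, and then again to make $m$ copies of replica 2. We obtain vectors $v,y_1,\dots,y_m,z_1,\dots,z_m$, of squared length at most $M$, with
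$$v\cdot y_i=r_{12},\qquad v\cdot z_i=r_{13},\qquad y_i\cdot z_j=c\quad\text{for all }i,j,$$
and with $y_i\cdot y_j\le c$ and $z_i\cdot z_j\le c$ for $i\ne j$.

The barycentres satisfy $|\bar y-\bar z|^2\le2(M-c)/m$, so $|r_{12}-r_{13}|\le2M/\sqrt m$. Since $m$ is arbitrary, $r_{12}=r_{13}$, which gives (1). For odd $f$ it also gives $r_{12}r_{13}r_{23}=c\,r_{12}^2\ge0$, and this product is unchanged by reversals. ∎

*Proof of (ii).* Take $k=0$ and $n=1$ in (5), with $g_1$ bounded and $\mathcal T$-measurable. Then $\mathbb E[g_2\mid\mathcal I_1]=g_1$, so $\mathbb E(g_1-g_2)^2=0$. Next take $k=1$. By reversal symmetry $\mathbb E[g_{12}\mid\mathcal I_1]=\mathbb E[g_{12}\mid\mathcal T]$, so (5) becomes (2).

For the triviality of $\mathcal T$ in model II we use the gauge and log-concavity argument of [13]. On the torus put $\tilde J_{xy}=J_{xy}\sigma^1_x\sigma^1_y$. The partition function $\mathcal Z$ is gauge invariant. Hence $\sigma^1$ is uniform and independent of $\tilde J$, and the density of $\tilde J$ is proportional to
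$$\exp\Big(-\tfrac12|\tilde J|^2+\beta\sum a(x-y)\tilde J_{xy}-\log \mathcal Z(\tilde J)\Big).$$
Since $\log \mathcal Z$ is convex, this law satisfies the Poincaré inequality with constant $1$ [24].

Consider a bounded Lipschitz local function of $(\tilde J,\sigma^1)$. By the Poincaré inequality for the product law, its average over a window of side $r$ has variance $O(r^{-d})$, uniformly in large $L$. In the limit its spatial average is constant. Such functions are dense in $L^1$, so $\mathcal I_1$ is trivial. ∎

*Proof of (iii).* We first repeat Panchenko's synchronization argument [25]. If $R$ and $R'$ are even overlaps, so is $R+R'$. Suppose $R_{12}<R_{13}$ and $R'_{12}>R'_{13}$. By (i), $R_{23}=R_{12}$ and $R'_{23}=R'_{13}$, and then $R+R'$ violates (1). So this event has probability zero.

Let $\pi$ be the law of $(R_{12},R'_{12})$ given $\mathcal T$. By (2), the conditional joint law of $(R_{12},R'_{12})$ and $(R_{13},R'_{13})$ dominates $\frac12\pi\otimes\pi$. The support of $\pi$ is therefore totally ordered coordinatewise. In particular, given $\mathcal T$, each of $R_{12}$ and $R'_{12}$ is a function of their sum.

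For a bond $\{x,y\}$, put $\psi_{xy}=\eta_x\eta_y\sigma^1_x\sigma^1_y\sigma^2_x\sigma^2_y$. For a local function $0\le\chi(\omega)\le1$, let $Q^\chi$ be the spatial average of $\chi\psi_{xy}/(dp^2)$. Both $Q^\chi$ and $Q-Q^\chi$ are even overlaps, so $Q^\chi$ is a function of $Q_{12}$ given $\mathcal T$.

Let $f$ be even. By treating its components separately and rescaling, we may assume it is scalar with $|f|<1$. Put
$$\Phi=R^f_{12}-\mathbb E[R^f_{12}\mid\mathcal T,Q_{12}].$$
Then $\mathbb E[\Phi Q^\chi]=0$ for all $\chi$, so $\mathbb E[\Phi\psi_{xy}\mid\omega]=0$ for every bond.

Apply Lemma 1 and the Proposition with $V_0=\{u,v\}$ sent to an occupied bond, and with $b=1+\sigma_u\sigma_vf(\omega,\sigma)$. Under $\Gamma_b$ the lattice spins still have law $\Gamma$, and given them $\sigma_u\sigma_v$ has mean $f$. We conclude that
$$\mathbb E[\Phi f(\omega,\sigma^1)f(\omega,\sigma^2)\mid\omega]=0.$$
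Hence $\mathbb E\Phi^2=\mathbb E[\Phi R^f_{12}]=0$. So $R^f_{12}$ is a function of $Q_{12}$ given $\mathcal T$, and this function is nondecreasing by synchronization.

Finally, let $f_r=(\eta_x\eta_y\sigma_x\sigma_y)_{x,y\in B_r}/(p|B_r|)$. Then $f_r(\omega,\sigma^1)\cdot f_r(\omega,\sigma^2)$ is the square of the site overlap in $B_r$. By the ergodic theorem, $R^{f_r}_{12}\to q_{12}^2$ in $L^1$. The statement for $|q|$ follows along an almost surely convergent subsequence. ∎

The Theorem does not decide whether the overlap distribution is trivial. If it is, all triangles are equilateral. There is, however, a model in which the distribution is known to be nontrivial: the ring of Kotliar, Anderson and Stein [26], which is model II with $d=1$ and $a(x)^2=|x|^{-\rho}$.

Let $\hat q_{ll'}=L^{-1}\sum_x\sigma^l_x\sigma^{l'}_x$ be its global overlap, and let $q^{(j)}_{ll'}$ be the overlap on $j$ consecutive sites. For $1<\rho<2$, the preprint [14] (Theorem 1, and the window estimate of Section 4) provides $c,C,T_0>0$ such that, at temperatures $T\le T_0$ and for all large $L$,
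$$\operatorname{Var}(\hat q_{12}^{\,2})\ge cT,\qquad \mathbb E\big(q^{(j)}_{12}-\hat q_{12}\big)^2\le CT\,j^{-(1-\rho/2)}. \tag{7}$$
Only the following corollary and the example after it rely on (7).

**Corollary.** *For the ring with $1<\rho<2$ and $0<T\le T_0$, and for every $\varepsilon>0$,*
$$\lim_{L\to\infty}\mathbb P\big(|\hat q_{12}|<\min\{|\hat q_{13}|,|\hat q_{23}|\}-\varepsilon\big)=0,\qquad \liminf_{L\to\infty}\mathbb E\big(|\hat q_{12}|-|\hat q_{13}|\big)^2\ge \frac{cT}{4}.$$
*Every limit law of the array $|\hat q_{ll'}|$ is a Ruelle cascade with a nondegenerate overlap distribution.*

*Proof.* From any sequence of sizes, extract one that defines a periodic limit. For fixed $j$ the array $q^{(j)}$ converges in law. In the limit, $q^{(j)}\to q$ almost surely as $j\to\infty$. By the second bound in (7), $\hat q$ converges in law to $q$.

The Theorem, with $\mathcal T$ trivial, now gives UM and the cascade. Identity (2) with $n=2$ gives $\mathbb E(|q_{12}|-|q_{13}|)^2=\operatorname{Var}|q_{12}|$, which is at least $\frac14\operatorname{Var}(q_{12}^2)\geq cT/4$. ∎

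For comparison, UM can fail when the disorder is unable to connect different parts of the system. Set $a(x)=0$ for odd $x$ and $a(x)^2=|x/2|^{-\rho}$ for even $x$. For even $L$ the system splits into two independent rings, with overlaps $q'$ and $q''$. At low temperature, the Corollary gives positive probability to having $|q'_{12}|<|q'_{13}|$ and $|q''_{12}|>|q''_{13}|$ together. Then $q'^2+q''^2$, which is a limit of even overlaps, violates (1). Translation invariance and Gaussian couplings are therefore not sufficient by themselves.

In summary, the site-diluted 3$d$ EA model with $p\le1/2$, and the pair models with a nonvanishing tail, are stochastically stable under all even local interactions. Their overlaps satisfy the full GG identities and are ultrametric at every positive temperature. In the one-dimensional power-law model the resulting tree is nontrivial at low temperature. Two questions remain open: whether the tree is nontrivial for the diluted model in $d=3$, and whether UM holds for strictly nearest-neighbour couplings with $p>1/2$, where the colour symmetry used in Lemma 3 is not available.
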